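\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newcommand\R{\mathbb{R}}
\newcommand\OO{\mathcal{O}}
\newcommand\EE{\mathcal{E}}
\newcommand\GG{\mathcal{G}}
\newcommand\NN{\mathcal{N}}
\newcommand\YY{\mathcal{Y}}
\newcommand\KK{\mathcal{K}}
\newcommand\LL{\mathcal{L}}
\newcommand\DD{\mathcal{D}}
\newcommand\XX{\mathcal{X}}
\newcommand\FF{\mathcal{F}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fv{\mathfrak{v}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\p{\partial}
\newcommand\e{\epsilon}
\newcommand\NL{\mathrm{NL}}

\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Strongly interacting bubbles and infinite time blow-up]{Strongly interacting bubbles and infinite time blow-up for the half-wave and mass critical fractional Schr\"odinger equations}
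\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing mass critical equation
$$i\p_tu-|\nabla|^\alpha u+|u|^{2\alpha/d}u=0,\qquad x\in\R^d,\quad d\geq1,\quad 0<\alpha<2.$$
Given any $K\geq2$ distinct points, with no symmetry assumption, we construct a zero energy solution made of $K$ ground state bubbles which concentrate at these points. The concentration is caused by the interaction between the tails of the bubbles, and it takes infinite time when $\alpha\leq d$. In particular, the cubic half-wave equation on the line has global solutions whose energy norm and higher Sobolev norms grow exponentially, at an explicit rate. The same proof gives minimal mass finite time blow-up for all $d$ and $\alpha$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the focusing mass critical fractional Schr\"odinger equation
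\begin{equation}\label{fnls}
i\p_tu-D^\alpha u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p=1+\frac{2\alpha}{d},\qquad x\in\R^d,
\end{equation}
where $D=|\nabla|$, $d\geq1$ and $0<\alpha<2$. The case $d=\alpha=1$ is the cubic half-wave equation
\begin{equation}\label{hw}
i\p_tu=Du-|u|^2u,\qquad x\in\R.
\end{equation}
We only deal with solutions in $\mathcal C(I,H^\ell)$ with $\ell\geq d+2$. By Gronwall's lemma in $L^2$, such a solution is determined by its value at one time. It conserves the mass and the energy
\[M(u)=\frac12\int|u|^2,\qquad E(u)=\frac12\int|D^{\alpha/2}u|^2-\frac1{p+1}\int|u|^{p+1}.\]
The scaling $u\mapsto\lambda^{-d/2}u(\lambda^{-\alpha}t,\lambda^{-1}x)$ preserves the equation and the mass.

Let $Q$ be the ground state, that is, the positive radial solution of
\[D^\alpha Q+Q=Q^p\]
which optimizes the Gagliardo--Nirenberg inequality. It is unique by \cite{FL,FLS}. One has $E(Q)=0$, and $E(u)\geq0$ if $M(u)=M(Q)$. Solutions with $M(u)<M(Q)$ are bounded in $H^{\alpha/2}$.

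For \eqref{hw}, Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed finite time blow-up solutions of mass $M(Q)$. See \cite{GL2,GL3} for $\alpha=1$, $d=2,3$, and \cite{CSZ} for sums of several such bubbles. Blow-up for negative energy is studied in \cite{BHL,ND} for radial data and in \cite{Lan,Park,KKP} near the ground state.

Concerning global solutions of \eqref{hw}, G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} built a two-soliton of small mass whose $H^1$ norm grows for a long time and then saturates. They asked whether the $H^1$ norm can be unbounded, and which growth rates are possible. Infinite cascades were recently obtained by Chen \cite{Chen}. To our knowledge, no global solution of \eqref{fnls} whose \emph{energy} norm tends to infinity was known, for any $d$ and $\alpha$.

\subsection{Main results}
Let $c_{d,\alpha}>0$ be the constant in the formula
\[D^\alpha g(x)=c_{d,\alpha}\,\mathrm{p.v.}\!\int\frac{g(x)-g(x')}{|x-x'|^{d+\alpha}}\,dx',\]
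so that $c_{1,1}=1/\pi$. Set $\Lambda=\frac d2+y\cdot\nabla$, $L_-=D^\alpha+1-Q^{p-1}$ and $c_0=\int\Lambda Q\,L_-^{-1}\Lambda Q>0$.

\begin{theorem*}[Strongly interacting bubbles at arbitrary points]
Let $d\geq1$, $0<\alpha<2$, $K\geq2$ and $\ell\geq d+2$. Let $x_1,\dots,x_K\in\R^d$ be distinct, and define $\omega>0$ by
\begin{equation}\label{omega}
\omega^2=\frac{c_{d,\alpha}\,(\int Q)^2}{Kc_0}\sum_{j=1}^K\sum_{k\neq j}\frac1{|x_j-x_k|^{d+\alpha}}.
\end{equation}
There exist a solution $u\in\mathcal C([t_0,T),H^\ell)$ of \eqref{fnls} with $M(u)=KM(Q)$ and $E(u)=0$, and functions $\lambda(t)>0$, $\gamma(t)\in\R$, such that for $0\leq\sigma\leq\ell$,
\begin{equation}\label{main}
\lambda(t)^\sigma\bigg\|u(t)-e^{i\gamma(t)}\sum_{j=1}^K\frac1{\lambda(t)^{d/2}}Q\Big(\frac{\cdot-x_j}{\lambda(t)}\Big)\bigg\|_{\dot H^\sigma}\to0\quad\mbox{as }t\to T.
\end{equation}
Moreover:
\begin{enumerate}[(i)]
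\item if $\alpha<d$, then $T=+\infty$ and $\lambda(t)\sim\big(\frac{d-\alpha}2\,\omega t\big)^{-\frac2{d-\alpha}}$;
\item if $\alpha=d=1$, then $T=+\infty$ and $\lambda(t)\sim e^{-\omega t}$;
\item if $\alpha>d=1$, then $T<+\infty$ and $\lambda(t)\sim\big(\frac{\alpha-1}2\,\omega(T-t)\big)^{\frac2{\alpha-1}}$.
\end{enumerate}
\end{theorem*}

Here $\sim$ means that the ratio tends to $1$. Since the bubbles are asymptotically orthogonal, case (ii) gives the following.

\begin{corollary}[Exponential growth for the half-wave equation]\label{cor}
For every $\ell\geq3$ and $K\geq2$, equation \eqref{hw} has a solution $u\in\mathcal C([t_0,+\infty),H^\ell(\R))$ such that, for all $0\leq\sigma\leq\ell$,
\[\|u(t)\|_{\dot H^\sigma}\sim\sqrt K\,\|Q\|_{\dot H^\sigma}\,e^{\sigma\omega t}\quad\mbox{as }t\to+\infty.\]
\end{corollary}

Two earlier results are closest to ours. For the cubic Schr\"odinger equation in the plane, Martel and Rapha\"el \cite{MR} discovered that bubbles placed at the vertices of a regular polygon can make each other concentrate in infinite time, with $\lambda(t)\approx1/\log t$. For the fractional equation, Zhao \cite{Zhao} recently constructed zero energy solutions with two strongly interacting bubbles which blow up in finite time. We therefore claim no novelty for $K=2$ in case (iii). The existence of solutions with three or more strongly interacting bubbles is stated as an open problem in \cite{Zhao}. The Main Theorem solves it for every configuration of points, and gives the two infinite time regimes (i) and (ii).

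With one bubble, the same proof extends the existence results of \cite{KLR,GL2,GL3} to all $d$ and $\alpha$.

\begin{theorem}[Minimal mass blow-up]\label{th:min}
Let $d\geq1$, $0<\alpha<2$, $\ell\geq d+2$, $E_0>0$ and $\omega=(2E_0/c_0)^{1/2}$. There exist $T<+\infty$ and a solution $u\in\mathcal C([t_0,T),H^\ell)$ of \eqref{fnls}, with $M(u)=M(Q)$ and $E(u)=E_0$, which satisfies \eqref{main} with $K=1$, $x_1=0$ and $\lambda(t)\sim\big(\frac\alpha2\,\omega(T-t)\big)^{2/\alpha}$.
\end{theorem}

\begin{remark}
The solutions of Corollary \ref{cor} have mass at least $2M(Q)$ and are unbounded in $H^{1/2}$. Our result says nothing about the growth rate of solutions that stay bounded in $H^{1/2}$, such as those of small mass considered in \cite{GLPR}.
\end{remark}

\begin{remark}
Our starting point is the idea used by Nguy\~{\^e}n \cite{N} for the gKdV equation. Solitons of equal size can be driven at leading order by their tails. The law of motion is read from the solvability conditions for a corrected ansatz, and one follows its zero energy orbit by estimates backwards in time.

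Here the tails act on the scale. Put $b=-\lambda^{\alpha-1}\dot\lambda$. Each bubble adds $\frac12c_0b^2$ to $\lambda^\alpha E+M-KM(Q)$, and each pair of bubbles with equal phases subtracts $c_{d,\alpha}(\int Q)^2(\lambda/|x_j-x_k|)^{d+\alpha}$. The balance gives $b=\omega\lambda^{(d+\alpha)/2}$, hence the three rates.
\end{remark}

\begin{remark}
Bubbles at arbitrary points were constructed in \cite{JM} for the energy critical wave equation, where there is no phase. The main difficulty here is that each phase turns at the large speed $\lambda_j^{-\alpha}$, that the bubbles feel different forces, and that the phases must nevertheless stay locked. In the time $ds=\lambda^{-\alpha}dt$, the relative phases obey at leading order the fourth order system $\p_s^4\theta=\lambda^{d+\alpha}A\theta$, where $A$ is a weighted graph Laplacian. Its stable, unstable and oscillating modes are all much faster than the concentration. We eliminate them by means of a slow manifold.
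\end{remark}

\begin{remark}
Several other tools are borrowed. Backward constructions go back to \cite{Merle,Martel}. The use of an ansatz of arbitrarily high order to absorb the constants in the energy estimate comes from \cite{KMR}; see also \cite{GLPR}. The first corrections to the profile are those of \cite{KLR}, and a Borel type summation of half-wave profiles appears in \cite{KKP}. To handle the non-smooth function $f$ we work with solutions that do not vanish, as in \cite{CN}.
\end{remark}

In Section \ref{s:app} we construct an approximate solution with an error smaller than any power of $\lambda$. In Section \ref{s:back} we solve the linearized equation with the loss of a fixed power of $\lambda$. Section \ref{s:con} concludes by a contraction argument.

\subsection{Notation and identities on the ground state}
We write $\la g,h\ra=\mathrm{Re}\int g\bar h$, $\la y\ra=(1+|y|^2)^{1/2}$ and $\|g\|^2_{H^{\alpha/2}}=\|g\|_{L^2}^2+\|D^{\alpha/2}g\|^2_{L^2}$. Linear always means $\R$-linear, and $f$ is viewed as a map of $\R^2$. The notation $O(\lambda^\infty)$ means $O(\lambda^N)$ for every $N$. Set
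\[n=d+\alpha,\qquad\kappa=\tfrac14\min(1,\alpha),\qquad J=\lceil1/(p-1)\rceil.\]
Note that $(p-1)n>\kappa$. The linearized operator $L=D^\alpha+1-f'(Q)$ acts by
\[L(g_1+ig_2)=L_+g_1+iL_-g_2,\qquad L_+=D^\alpha+1-pQ^{p-1}.\]
We use the following results of \cite[Proposition 3.1 and Theorem 3]{FLS}: $Q$ is smooth,
\begin{equation}\label{FLS}
\la y\ra^{-n}\lesssim Q(y)\lesssim\la y\ra^{-n},\qquad\ker L_+=\mathrm{span}\{\p_1Q,\dots,\p_dQ\}.
\end{equation}
Since $Q>0$, we have $L_-\geq0$ and $\ker L_-=\R Q$. Since $Q$ minimizes $E$ at fixed mass, $L_+\geq0$ on $Q^\perp$. Both operators have essential spectrum $[1,\infty)$. Scaling gives $L_+\Lambda Q=-\alpha Q$, and integrating the equation gives $\int Q^p=\int Q$.

For $0<r\leq n$, let $\YY^r$ be the Fr\'echet space of smooth functions with $|\nabla^qg|\lesssim\la y\ra^{-r-q}$ for all $q\geq0$.

\begin{lemma}\label{l:Y}
\begin{enumerate}[(a)]
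\item The operators $D^\alpha$ and $(1+D^\alpha)^{-1}$ are continuous on $\YY^r$.
\item $Q\in\YY^n$ and, as $|y|\to\infty$,
\begin{equation}\label{tail}
Q(y)=\frac{c_{d,\alpha}\int Q}{|y|^n}\big(1+O(|y|^{-\kappa})\big),\qquad(Q^p*Q)(y)=\frac{c_{d,\alpha}(\int Q)^2}{|y|^n}\big(1+O(|y|^{-\kappa})\big).
\end{equation}
\item On functions orthogonal to $\ker L$, the operator $L$ has a right inverse $L^{-1}$ which is continuous on every $\YY^r$. It commutes with conjugation and with $y\mapsto-y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If a compactly supported symbol has derivatives of order $q$ bounded by $C_q|\xi|^{\alpha-q}$, a dyadic decomposition shows that its inverse Fourier transform is in $\YY^n$. At high frequency, $|\xi|^\alpha$ and $(1+|\xi|^\alpha)^{-1}$ are standard symbols. Hence the kernels of $D^\alpha$ and $\mathsf R=(1+D^\alpha)^{-1}$ are sums of a function $\mathsf k\in\YY^n$ and a compactly supported distribution, which for $\mathsf R$ is an $L^1$ function.

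Let $|y|=R\geq1$, and let $\chi_R$ be a rescaled cut-off equal to $1$ on $B(0,R/4)$ and supported in $B(0,R/2)$. Then
\[|\nabla^q(\mathsf k*g)(y)|\lesssim R^{-n-q}\|\chi_Rg\|_{L^1}+\|\nabla^q((1-\chi_R)g)\|_{L^\infty}.\]
This proves (a). It also shows that, for any $r\geq0$ and $q\geq0$, $\mathsf R$ preserves the property
\[\mathrm P(r,q):\qquad|\nabla^{q'}g|\lesssim\la y\ra^{-\min(r,\,n+q')}\quad\mbox{for }0\leq q'\leq q.\]

(b) Let $q\geq1$ and assume that $|\nabla^{q'}Q|\lesssim\la y\ra^{-n-q'}$ for $q'<q$. By the lower bound in \eqref{FLS},
\[\nabla^{q'}(Q^p)=O(\la y\ra^{-pn-q'})\quad(q'<q),\qquad\nabla^q(Q^p)=pQ^{p-1}\nabla^qQ+O(\la y\ra^{-pn-q}).\]
The chain rule also shows that $Q\in\mathcal C^{q-1,a}(\R^d)$ implies $Q^p\in\mathcal C^{q-1,a}(\R^d)$ for $0\leq a<1$. Now $Q=\mathsf RQ^p$, and $\mathsf R$ gains $\alpha$ derivatives in the H\"older--Zygmund scale. After finitely many steps we find that $\nabla^qQ$ is bounded, so $Q$ satisfies $\mathrm P(0,q)$. If $Q$ satisfies $\mathrm P(r,q)$, then $Q^p$, and hence $Q$, satisfies $\mathrm P(r+(p-1)n,q)$. Iterating gives $|\nabla^qQ|\lesssim\la y\ra^{-n-q}$. Thus $Q\in\YY^n$.

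Next write $Q=Q^p-D^\alpha((1-\chi_R)Q)-D^\alpha(\chi_RQ)$ at a point $y$ with $|y|=R$. The first two terms are $O(R^{-pn})$ and $O(R^{-n-\alpha})$. The last one equals $c_{d,\alpha}\int(\chi_RQ)(y')|y-y'|^{-n}dy'$. Since $\int|y'|^\kappa Q<\infty$, the first expansion follows. For the second, use the first in $\int Q^p(y')Q(y-y')dy'$ on $|y'|\leq R/2$; the remaining region contributes $O(R^{-pn})$.

(c) Let $g\in\YY^n$ be orthogonal to $\ker L$, and let $h\in L^2$ be the solution of $Lh=g$ orthogonal to $\ker L$. From $h=\mathsf R(f'(Q)h+g)$ we get $h\in H^\infty$, and then $\mathrm P(r,q)$ for all $r,q$ as above. So $h\in\YY^n$, and $g\mapsto h$ is continuous by the closed graph theorem. For $g\in\YY^r$, put $h_0=\sum_{q<J}(\mathsf Rf'(Q))^q\mathsf Rg\in\YY^r$. Then $g-Lh_0=(f'(Q)\mathsf R)^Jg$ belongs to $\YY^n$ and is orthogonal to $\ker L$, so the first case applies to it.
\end{proof}

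Define real functions $S$, $G=(G_1,\dots,G_d)$ and $\rho$ in $\YY^n$, orthogonal to the kernels of the respective operators, by
\[L_-S=\Lambda Q,\qquad L_-G=-\nabla Q,\qquad L_+\rho=-S.\]
The functions $S,\rho$ are radial, and $G$ is $y$ times a radial function. For some $c_1>0$ and all $v\in\R^d$,
\begin{equation}\label{pair}
\la\Lambda Q,Q\ra=0,\qquad\la\Lambda Q,S\ra=c_0,\qquad\la\rho,Q\ra=c_0/\alpha,\qquad\la v\cdot G,\nabla Q\ra=-c_1v.
\end{equation}
Let $\KK$ be the real span of $iQ,\Lambda Q,iS,\rho$ and the components of $\nabla Q$, $iG$. Then $L\KK\subset i\KK$. By \eqref{pair} and parity, the form $\la\phi,i\phi'\ra$ is nondegenerate on $\KK$.

As in \cite{We}, there is $c\in(0,1)$ such that
\begin{equation}\label{coer}
\la L\eta,\eta\ra\geq c\|\eta\|^2_{H^{\alpha/2}}\quad\mbox{for all }\eta\perp i\KK.
\end{equation}
Indeed, such $\eta=\eta_1+i\eta_2$ has $\eta_1\perp Q,S,G$ and $\eta_2\perp\rho$, so the form is nonnegative. If it vanishes, then $\eta_2\in\R Q$ and $L_+\eta_1\in\R Q$. Thus $\eta_1\in\mathrm{span}\{\Lambda Q,\nabla Q\}$, and \eqref{pair} gives $\eta=0$. Since the potential term is compact, \eqref{coer} follows.

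\section{Approximate solution}\label{s:app}

We prove the Main Theorem and Theorem \ref{th:min} together. If $K\geq2$, set $E_0=0$ and
\[\nu=n/2,\qquad\varpi(y)=\la y\ra^{-\kappa}\la\lambda y\ra^{\kappa-n}\approx\min\big(\la y\ra^{-\kappa},\lambda^{\kappa-n}\la y\ra^{-n}\big).\]
If $K=1$, set $\nu=\alpha/2$ and $\varpi=Q$. In both cases let $\delta=\lambda^\nu$. For $0<\lambda\leq1$,
\begin{equation}\label{weights}
\delta^{1/2}\leq\lambda^\kappa,\qquad Q\lesssim\varpi\lesssim1,\qquad\delta^2\varpi\lesssim\lambda^\kappa Q,\qquad\|\delta\varpi\|_{L^2}\lesssim\lambda^{\alpha/2}.
\end{equation}

\subsection{System of modulation equations}
Let $\Pi=\{\theta\in\R^K:\sum_j\theta_j=0\}$. The parameters are
\[\lambda>0,\qquad\gamma,b,m\in\R,\qquad z_j,v_j\in\R^d,\qquad\theta=\theta^{(0)},\theta^{(1)},\theta^{(2)},\theta^{(3)}\in\Pi.\]
With $\Omega_j=1+\theta_j^{(1)}$, the parameters of the $j$-th bubble are $z_j$, $v_j$ and
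\begin{equation}\label{indiv}
\gamma_j=\gamma+\theta_j,\qquad\lambda_j=\lambda\Omega_j^{-1/\alpha},\qquad b_j=\frac b{\Omega_j}+\frac{\theta_j^{(2)}}{\alpha\Omega_j^2},\qquad m_j=m+\frac{\theta_j^{(3)}}\alpha.
\end{equation}
The modulation equations, in the time $ds=\lambda^{-\alpha}dt$, are given by the vector field $X$ with
\begin{equation}\label{X}
\begin{gathered}
X\gamma=1,\qquad X\lambda=-b\lambda,\qquad Xb=m,\qquad X\theta^{(q)}=\theta^{(q+1)}\quad(q=0,1,2),\\
Xz_j=\Omega_j\lambda_jv_j,\qquad Xm_j=\fm_j,\qquad Xv_j=\fv_j.
\end{gathered}
\end{equation}
The functions $\fm_j,\fv_j$ are to be found. Prescribing all the $Xm_j$ is the same as prescribing $Xm$ and $X\theta^{(3)}$. Note that $X\gamma_j=\Omega_j$ and $X\lambda_j=-\Omega_jb_j\lambda_j$.

We use the rescaled coordinates $\Gamma=(\gamma,\log\lambda,Z,Y)$, where $Z=(\beta,\mu,\zeta,w)$, $Y=(Y_0,\dots,Y_3)$ and
\[b=\delta\beta,\qquad m=\delta^2\mu,\qquad z_j=x_j+\lambda\zeta_j,\qquad v_j=\delta w_j,\qquad\theta^{(q)}=\delta^{\frac{q+1}2}Y_q.\]
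They range over
\begin{equation}\label{dom}
|\beta-\omega|\leq\omega/2,\qquad|\mu|\leq\mu_0,\qquad|\zeta|\leq1,\qquad|w|\leq1,\qquad|Y|\leq1,
\end{equation}
where $\mu_0$ is fixed in Section \ref{s:traj}. The scale $\lambda$ is always taken small enough.

For a smooth function $g(\lambda,Z,Y,y)$ and a positive weight $\varrho(\lambda,y)$, we write $g=\OO(\varrho)$ if $g$, and each of its derivatives by a finite product of
\[\lambda\p_\lambda,\qquad\p_Z,\qquad\p_Y,\qquad\la y\ra\p_y,\]
is bounded by a constant times $\varrho$. The plain symbol $O$ carries no information on derivatives.

We shall use asymptotic summation (Borel's lemma, see \cite[\S18.1]{Ho}). Let $g_q=\OO(\lambda^{a_q}\varrho)$ with $a_q\uparrow\infty$. If $\chi$ is a cut-off equal to $1$ near $0$ and $\varepsilon_q\to0$ fast enough, then $g=\sum_q\chi(\lambda/\varepsilon_q)g_q$ satisfies $g-\sum_{q<q'}g_q=\OO(\lambda^{a_{q'}}\varrho)$ for every $q'$. This operation preserves reality, parity, linearity in $Y$, and independence of any of the variables $Z,Y$.

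Finally, set
\[[g]_j(x)=\frac{e^{i\gamma_j}}{\lambda_j^{d/2}}\,g\Big(\frac{x-z_j}{\lambda_j}\Big),\qquad\varphi_j=b_jS+v_j\cdot G,\qquad B_j=b_j\Lambda-v_j\cdot\nabla,\]
so that $L_-\varphi_j=B_jQ$.

\begin{proposition}[Approximate solution and its flow]\label{p:app}
There exist $W_j$, $\fm_j$, $\fv_j$ such that $U(\Gamma)=\sum_j[W_j]_j$ has the following properties.
\begin{enumerate}[(a)]
\item Profile. $W_j=Q+i\varphi_j+m_j\rho+R_j$ with $R_j=R_j^0+R_j^1+\OO(\delta^3\varpi)$. Here $R_j^0=\OO(\delta^2\varpi)$ is independent of $(\mu,Y)$, and $R_j^1=\OO(\delta^{5/2}\varpi)$ is independent of $(\mu,Y_3)$.
\item Error. We have
\begin{equation}\label{Psi}
\Psi(\Gamma):=i\lambda^{-\alpha}XU-D^\alpha U+f(U)=\sum_j\lambda_j^{-\alpha}[\EE_j]_j,\qquad\EE_j=\OO(\lambda^\infty Q).
\end{equation}
\item Flow. There is a symmetric, uniformly positive definite operator $A=A(\lambda,Z)=\OO(1)$ on $\Pi$ such that
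\[\fm_j=\alpha^{-1}\delta^2(A\theta)_j+\OO(\delta^3),\qquad\fv_j=\OO(\delta^2).\]
If $K\geq2$, then $\fv_j=-bv_j+O(\delta^2\lambda+\delta^{5/2}|Y|+\delta^3)$. If $K=1$, then $\fv_1=0$ when $\zeta=w=0$.
\item Mass and energy. There is a bounded function $g_0(\lambda,\beta,\zeta,w)$, independent of $\mu_0$, such that
\begin{align}
M(U)-KM(Q)&=\delta^2\Big(\frac{Kc_0}\alpha(\mu-g_0)+O(\lambda^\kappa)\Big),\label{mass}\\
\lambda^\alpha(E(U)-E_0)+M(U)-KM(Q)&=\delta^2\Big(\frac{Kc_0}2(\beta^2-\omega^2)+\frac{c_1}2|w|^2+O(\lambda^\kappa)\Big).\label{action}
\end{align}
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{p:app}}
We first share the interaction among the bubbles. Fix a smooth partition of unity $\sum_j\chi_j=1$ on $\R^d$ such that $\chi_j=1$ near $x_j$ and $\nabla\chi_j$ has compact support. Put $\tilde\chi_j(y)=\chi_j(z_j+\lambda_jy)$. For $k\neq j$, define $T_{jk}$ by $[T_{jk}]_j=[W_k]_k$, that is,
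\[T_{jk}(y)=\Big(\frac{\lambda_j}{\lambda_k}\Big)^{d/2}e^{i(\theta_k-\theta_j)}W_k(y_{jk}),\qquad y_{jk}=\frac{z_j-z_k+\lambda_jy}{\lambda_k}.\]
Let $T_j=\sum_{k\neq j}T_{jk}$ and
\begin{gather*}
\GG_j(W)=\tilde\chi_j\Big(f(W_j+T_j)-f(W_j)-\sum_{k\neq j}f(T_{jk})\Big),\\
\NN_j(W)=-(D^\alpha+1)W_j+f(W_j)+\GG_j(W).
\end{gather*}
By \eqref{X}, the decomposition of $\Psi$ in \eqref{Psi} holds with
\begin{equation}\label{Ej}
\EE_j=i\Omega_j^{-1}XW_j+iB_jW_j+\NN_j(W),
\end{equation}
where $X$ acts at fixed $y$.

\begin{lemma}[Size of the interaction]\label{l:int}
Assume that $W_k=Q+\OO(\lambda^\kappa Q)$ for all $k$. Then $\GG_j(W)=\OO(\delta^2\varpi)$. The same bound holds for the derivatives of any order of $\GG_j$ with respect to $\theta$, to $\theta^{(1)}$, and to $W$ in directions of size $\OO(Q)$. Moreover,
\begin{equation}\label{dN}
d\NN_j(W)h=-Lh_j+\OO(\lambda^\kappa\varpi)\qquad\mbox{if }h_k=\OO(\varpi)\mbox{ for all }k.
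\end{equation}
\end{lemma}

\begin{proof}
The function $f$ is smooth and homogeneous of degree $p$ away from $0$. Thus $f'(W_j)-f'(Q)=\OO(\lambda^\kappa)$, which settles the case $K=1$.

Let $K\geq2$. On the support of $\tilde\chi_j$ we have $|y_{jk}|\approx\lambda^{-1}\la\lambda y\ra$ and $y_{jk}=\OO(|y_{jk}|)$. Hence, on this set,
\[T_{jk}=\OO(\delta^2\la\lambda y\ra^{-n}),\qquad\delta^2\la\lambda y\ra^{-n}\lesssim Q,\qquad Q^{p-1}\la\lambda y\ra^{-n}\lesssim\varpi.\]
Also $\tilde\chi_j=\OO(1)$. For $0\leq\sigma\leq1$, the quotients $(W_j+\sigma T_j)/Q$ and $T_{jk}/Q(y_{jk})$ are $\OO(1)$ and stay in a compact subset of $\{\mathrm{Re}\,z>0\}$. So the formula
\[\GG_j=\tilde\chi_j\Big(\int_0^1f'(W_j+\sigma T_j)T_j\,d\sigma-\sum_{k\neq j}f(T_{jk})\Big)\]
gives $\GG_j=\OO(Q^{p-1}\delta^2\la\lambda y\ra^{-n})=\OO(\delta^2\varpi)$. Each of the derivatives in the statement preserves the bounds on $\tilde\chi_j$, $W_j$ and $T_{jk}$, and hence this bound.

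In $d\GG_j(W)h$, the coefficient of $h_j$ is $\OO(Q^{p-2}\delta^2\la\lambda y\ra^{-n})=\OO(\delta^2\varpi/Q)=\OO(\lambda^\kappa)$. The coefficient of $h_k(y_{jk})$ is $\OO(Q^{p-1})$, and $h_k(y_{jk})=\OO(\lambda^\kappa\la\lambda y\ra^{-n})$. This proves \eqref{dN}.
\end{proof}

Given $g=\OO(\lambda^a\varpi)$, by \eqref{pair} there are unique $\fm\in\R$ and $\fv\in\R^d$ such that $g+i\fm\rho-\fv\cdot G$ is orthogonal to $\ker L=\mathrm{span}\{iQ,\nabla Q\}$. Lemma \ref{l:Y}(c), with $r=\kappa$ and $r=n$, then gives $h$ with
\begin{equation}\label{solve}
-Lh+i\fm\rho-\fv\cdot G+g=0,\qquad h=\OO(\lambda^a\varpi),\qquad\fm,\fv=\OO(\lambda^a).
\end{equation}
If $g$ is real, then $h$ is real and $\fm=0$. If $g$ is imaginary, then $h$ is imaginary and $\fv=0$.

\medskip
\noindent\textbf{Step 1.} \emph{Order $\delta^2$.} For $\varphi=bS+v\cdot G$ and $B=b\Lambda-v\cdot\nabla$, let
\[H(b,v)=\tfrac{p-1}2Q^{p-2}\varphi^2-B\varphi.\]
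We look for real functions $V_j=Q+R_j^0$ and vectors $\fv_j^0$ such that
\begin{equation}\label{static}
\NN_j(V)+H(b,v_j)-\fv_j^0\cdot G=\OO(\lambda^\infty\varpi).
\end{equation}
Here and below, $\NN_j(V)$ and its derivatives are evaluated at $Y=0$. For $V_j=Q$ and $\fv_j^0=0$, the left side is real and $\OO(\delta^2\varpi)$. By \eqref{dN}, correcting it through \eqref{solve} gains a factor $\lambda^\kappa$. By \eqref{weights}, the corrected profiles still satisfy the hypothesis of Lemma \ref{l:int}. Iteration and asymptotic summation give \eqref{static}, with $R_j^0=\OO(\delta^2\varpi)$ and $\fv_j^0=\OO(\delta^2)$ independent of $(\mu,Y)$.

\medskip
\noindent\textbf{Step 2.} \emph{Order $\delta^{5/2}$.} Set
\[\EE_j^1=\p_\theta\NN_j(V)\theta+\theta_j^{(2)}\big(bS+\alpha^{-1}\p_bH(b,v_j)\big)=\OO(\delta^{5/2}\varpi).\]
The first term is imaginary and the second is real. The same iteration solves the linear system
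\begin{equation}\label{linear}
d\NN_j(V)R^1+i\fm_j^1\rho-\fv_j^1\cdot G+\EE_j^1=\OO(\lambda^\infty\varpi),
\end{equation}
with $R_j^1=\OO(\delta^{5/2}\varpi)$ and $\fm_j^1,\fv_j^1=\OO(\delta^{5/2})$. These functions are linear in $(Y_0,Y_2)$, with coefficients independent of $(\mu,Y)$. Since $V$ is real, the real and imaginary parts of \eqref{linear} decouple. Thus $\mathrm{Im}\,R^1$ and $\fm^1$ are linear in $\theta$ alone.

Take $W_j=V_j+i\varphi_j+m_j\rho+R_j^1$, $\fm_j=\fm_j^1$ and $\fv_j=\fv_j^0+\fv_j^1$. We claim that $\EE_j=\OO(\delta^3\varpi)$. Whenever $\fm_j=\OO(\delta^{5/2})$ and $\fv_j=\OO(\delta^2)$, we have by \eqref{X}
\begin{equation}\label{Xsize}
X(\log\lambda,\beta,\zeta,w)=\OO(\delta),\qquad X(\mu,Y)=\OO(\delta^{1/2}).
\end{equation}
So $XR_j^0$ and $XR_j^1$ are $\OO(\delta^3\varpi)$. By \eqref{indiv}, $Xb_j=m_j-b\theta_j^{(2)}+\OO(\delta^3)$. Modulo $\OO(\delta^3\varpi)$, we obtain
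\begin{align*}
i\Omega_j^{-1}XW_j&\equiv-(m_j-b\theta_j^{(2)})S-\fv_j\cdot G+i\fm_j\rho,\\
iB_jW_j&\equiv iB_jQ-B_j\varphi_j,\\
f(W_j)&\equiv f(V_j)+f'(V_j)R_j^1+f'(Q)(i\varphi_j+m_j\rho)+\tfrac{p-1}2Q^{p-2}\varphi_j^2,\\
\GG_j(W)&\equiv\GG_j(V)+d\GG_j(V)R^1+\p_\theta\GG_j(V)\theta.
\end{align*}
The third line is Taylor's formula, with $(f'(V_j)-f'(Q))i\varphi_j=\OO(\delta^3\varpi)$ and $R_j^1=\OO(\delta^{1/2}Q)$. The fourth follows from Lemma \ref{l:int}: the variations due to $\varphi_k$, $m_k\rho$ and $\theta^{(1)}$ have relative size at most $\delta$, and those due to $\theta$ and $R^1$ have relative size at most $\delta^{1/2}$.

Now insert these expansions in \eqref{Ej}. Use $L(i\varphi_j+m_j\rho)=iB_jQ-m_jS$ and
\[H(b_j,v_j)=H(b,v_j)+\alpha^{-1}\theta_j^{(2)}\p_bH(b,v_j)+\OO(\delta^3Q).\]
What remains, modulo $\OO(\delta^3\varpi)$, is the sum of the left sides of \eqref{static} and \eqref{linear}. This proves the claim.

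\medskip
\noindent\textbf{Step 3.} \emph{Higher orders.} Suppose that $W_j$ has the form (a), that
\begin{equation}\label{mv}
\fm_j=\fm_j^1+\OO(\delta^3),\qquad\fv_j=\fv_j^0+\fv_j^1+\OO(\delta^3),
\end{equation}
and that $\EE_j=\OO(\delta^a\varpi)$ with $a\geq3$. Let $(h_j,\fm_j',\fv_j')$ solve \eqref{solve} with $g=\EE_j$, and add it to $(R_j,\fm_j,\fv_j)$. The vector field changes by
\[X'=\OO(\delta^{a-2})\p_{(\mu,Y_3)}+\OO(\delta^{a-1})\p_w.\]
Since $R_j^0$ and $R_j^1$ do not depend on $(\mu,Y_3)$,
\[iX'W_j=i\fm_j'\rho-\fv_j'\cdot G+\OO(\delta^{a+1}\varpi).\]
By \eqref{Xsize}, $(X+X')h_j$ and $B_jh_j$ are $\OO(\delta^{a+1/2}\varpi)$. By \eqref{dN}, $\NN_j$ changes by $-Lh_j+\OO(\lambda^\kappa\delta^a\varpi)$. Hence the new error is $\OO(\lambda^\kappa\delta^a\varpi)$.

We iterate and sum asymptotically. By the same estimates and Lemma \ref{l:Y}(a), any change of $(R_j,\fm_j,\fv_j)$ of order $\delta^a$ changes $\EE_j$ by $\OO(\delta^a\varpi)$. So the sum satisfies (a), (b) and \eqref{mv}.

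\medskip
\noindent\textbf{Step 4.} \emph{Proof of (c).} If $K=1$, the whole construction commutes with $(y,\zeta,w)\mapsto-(y,\zeta,w)$, so $\fv_1$ is odd in $(\zeta,w)$. Since $\Pi=\{0\}$, this proves (c). Let $K\geq2$.

We first compute $\fv_j^0$. The operator $B$ is skew-adjoint, and
\[\la\tfrac{p-1}2Q^{p-2}\varphi^2,\nabla Q\ra=-\la Q^{p-1}\varphi,\nabla\varphi\ra=\la L_-\varphi,\nabla\varphi\ra=-\la\nabla BQ,\varphi\ra.\]
Therefore $\la H(b,v),\nabla Q\ra=\la\varphi,[B,\nabla]Q\ra=-b\la\varphi,\nabla Q\ra=c_1bv$. Pairing \eqref{static} with $\nabla Q$ gives
\[c_1(\fv_j^0+bv_j)=-\big\la f(V_j)-f(Q)-f'(Q)R_j^0+\GG_j(V),\nabla Q\big\ra+O(\lambda^\infty).\]
On a ball $|y|\leq c/\lambda$ where $\tilde\chi_j=1$, the function paired with $\nabla Q$ equals
\[pQ^{p-1}T_j-\sum_{k\neq j}T_{jk}^p+O(\delta^4Q^{p-2}).\]
Since $T_{jk}(y)=T_{jk}(0)+O(\delta^2\lambda|y|)$, it is even up to $O(\delta^2\lambda|y|+\delta^4Q^{p-2})$. Outside the ball it is $O(Q^p)$. Using $|\nabla Q|\lesssim Q/\la y\ra$, we get
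\[|\fv_j^0+bv_j|\lesssim\delta^2\lambda+\delta^4\lambda^{1-d}+\lambda^{pn+1}\lesssim\delta^2\lambda.\]
With \eqref{mv}, this proves the statement on $\fv_j$.

Next write $\fm^1=\alpha^{-1}\delta^2\hat A\theta$ and $\mathrm{Im}\,R_j^1=h_j[\theta]$. Then $\hat A=\OO(1)$ and $h_j[\theta]=O(\delta^2|\theta|\varpi)$. Extend both maps to $\theta\in\R^K$ by $0$ on constant vectors. The imaginary part of \eqref{linear} remains valid, because
\[\p_\theta\NN_j(V)\theta=i\tilde\chi_j\sum_{k\neq j}(\theta_k-\theta_j)\big((V_j+T_j)^{p-1}-T_{jk}^{p-1}\big)T_{jk}\]
vanishes on constant vectors. Pair \eqref{linear} with $iQ$. By \eqref{dN}, \eqref{tail} and dominated convergence, as $\lambda\to0$ and uniformly in $Z$,
\begin{equation}\label{graph}
(\hat A\theta)_j\to\frac{\alpha^2c_{d,\alpha}(\int Q)^2}{c_0}\sum_{k\neq j}\frac{\theta_j-\theta_k}{|x_j-x_k|^n}.
\end{equation}
The limit is symmetric and positive definite on $\Pi$.

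We need the symmetry to a higher order. Write $g^{(j)}=g(\cdot-z_j/\lambda)$. When $\theta^{(1)}=0$, the definition of $\NN_j$ gives
\[\sum_je^{i\theta_j}\NN_j(W)^{(j)}=-(D^\alpha+1)\mathbf W+f(\mathbf W),\qquad\mathbf W=\sum_je^{i\theta_j}W_j^{(j)}.\]
Differentiate this at $(\theta,W)=(0,V)$ in the direction $(\theta,ih[\theta])$, with $|\theta|\leq1$, and use \eqref{linear}. With $\mathbf V=\sum_jV_j^{(j)}$ and $\psi[\theta]=\sum_j(\theta_jV_j+h_j[\theta])^{(j)}$, we find
\[(D^\alpha+1-\mathbf V^{p-1})\psi[\theta]=\sum_j\big(\alpha^{-1}\delta^2(\hat A\theta)_j\,\rho-\theta_j\NN_j(V)\big)^{(j)}+O_{L^2}(\lambda^\infty).\]
By \eqref{static}, $\NN_j(V)=O(\delta^2Q)$. For $|\theta'|\leq1$ we have $\psi[\theta']=\sum_k\theta_k'Q^{(k)}+O_{L^\infty}(\delta^2)$. Since $Q*Q\lesssim Q$, it follows that
\[\big\la(D^\alpha+1-\mathbf V^{p-1})\psi[\theta],\psi[\theta']\big\ra=\frac{c_0\delta^2}{\alpha^2}\,\hat A\theta\cdot\theta'-\sum_j\theta_j\theta_j'\la\NN_j(V),Q\ra+O(\delta^4).\]
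The left side and the last sum are symmetric in $(\theta,\theta')$. Hence $\hat A-\hat A^{T}=O(\delta^2)$. Since $\hat A=\OO(1)$, interpolation between derivatives in $(\log\lambda,Z)$ gives $\hat A-\hat A^T=\OO(\delta)$.

Let $A$ be the compression to $\Pi$ of $\frac12(\hat A+\hat A^T)$. As $\hat A$ vanishes on constant vectors, $\hat A=A+\OO(\delta)$ on $\Pi$. By \eqref{graph} and \eqref{mv}, (c) follows.

\medskip
\noindent\textbf{Step 5.} \emph{Proof of (d).} Define $u_j$ by $[W_j]_j(x)=e^{i\gamma}\lambda^{-d/2}u_j(x/\lambda)$, and let $\mathcal S=E+M$. Then $\lambda^\alpha E(U)+M(U)=\mathcal S(\sum_ju_j)$. By \eqref{weights} and Lemma \ref{l:Y}(a), we have pointwise
\begin{equation}\label{uj}
u_j=Q^{(j)}(1+O(\lambda^\kappa)),\qquad(D^\alpha+1)u_j=(Q^p)^{(j)}+O(\lambda^\kappa Q^{(j)}).
\end{equation}
Also $W_j-Q=i(bS+v_j\cdot G)+O_{H^1}(\delta\lambda^\kappa)$. Expanding the mass and using $\sum_jm_j=Km$, we obtain \eqref{mass} with $g_0$ defined by
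\[-\frac{Kc_0}\alpha\delta^2g_0=\sum_j\Big(\la R_j^0,Q\ra+\frac12\|bS+v_j\cdot G\|_{L^2}^2\Big)+\sum_{j<k}\la Q^{(j)},Q^{(k)}\ra.\]

Since $\mathcal S'(Q)=0$, $\mathcal S''(Q)=L$ and $|W_j-Q|\lesssim\lambda^\kappa Q$,
\[\mathcal S(W_j)=M(Q)+\tfrac12(c_0b^2+c_1|v_j|^2)+O(\delta^2\lambda^\kappa).\]
Moreover $\mathcal S(u_j)=\mathcal S(W_j)+\theta_j^{(1)}E(W_j)$, and $E(W_j)=\mathcal S(W_j)-M(W_j)=O(\delta^2)$. For $K=1$ this gives \eqref{action}, since $\lambda^\alpha E_0=\frac12c_0\omega^2\delta^2$.

For $K\geq2$, we claim that
\[\mathcal S\Big(\sum_ju_j\Big)-\sum_j\mathcal S(u_j)=\sum_{j<k}\la(D^\alpha+1)u_j,u_k\ra-\sum_{j\neq k}\la f(u_j),u_k\ra+O(\delta^2\lambda^\kappa).\]
Indeed, at each point let $a_1\geq a_2$ be the two largest of the $|u_j|$. The integrand of the remainder is $O(a_1^{p-1}a_2^2+a_1a_2^p)=O(a_1a_2^{\min(p,2)})$, and $a_2\lesssim\delta^2$ everywhere. This proves the claim. By \eqref{uj}, \eqref{tail} and \eqref{omega}, the right side equals
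\[-\sum_{j<k}(Q^p*Q)\Big(\frac{z_j-z_k}\lambda\Big)+O(\delta^2\lambda^\kappa)=-\frac{Kc_0}2\omega^2\delta^2+O(\delta^2\lambda^\kappa).\]
This proves \eqref{action}. \qed

\subsection{Solution of the modulation equations}\label{s:traj}
Fix $\mu_0=\sup|g_0|+1$. We use the slow time $d\tau=\delta\,ds=\lambda^{\nu-\alpha}dt$. By \eqref{X} and Proposition \ref{p:app}(c), the flow of $X$ reads
\begin{equation}\label{ode}
\gamma_\tau=\delta^{-1},\qquad(\log\lambda)_\tau=-\beta,\qquad Z_\tau=F_Z,\qquad Y_\tau=\delta^{-1/2}\mathcal AY+F_Y,
\end{equation}
where $F_Z,F_Y=\OO(1)$ and $\mathcal AY=(Y_1,Y_2,Y_3,AY_0)$. For the equation of $\mu$, we used $\sum_j(A\theta)_j=0$.

\begin{lemma}[A phase-locked trajectory]\label{l:traj}
There is a curve $\Gamma(t)$ in \eqref{dom}, defined for $t$ close to some $T\leq+\infty$, such that $\lambda(t)\to0$ as $t\to T$ and
\[\dot\Gamma=\lambda^{-\alpha}X(\Gamma)+O(\lambda^\infty),\qquad\dot\gamma=\lambda^{-\alpha},\qquad\dot\lambda=-\beta\lambda^{1+\nu-\alpha}.\]
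Along this curve, $|Y|\lesssim\delta^{1/2}$, $|\beta-\omega|+|\zeta|+|w|\lesssim\lambda^\kappa$, $M(U)\to KM(Q)$ and $E(U)\to E_0$.
\end{lemma}

\begin{proof}
We first construct an almost invariant graph $Y=\Phi(\lambda,Z)$. The defect of invariance is
\[\Delta(\Phi)=\delta^{-1/2}\mathcal A\Phi+F_Y(\lambda,Z,\Phi)+\beta\lambda\p_\lambda\Phi-\p_Z\Phi\,F_Z(\lambda,Z,\Phi).\]
We have $\Delta(0)=\OO(1)$ and $\mathcal A^{-1}=\OO(1)$. If $\Phi=\OO(\delta^{1/2})$ and $\Delta(\Phi)=\OO(\delta^a)$ with $a\geq0$, then $\Phi-\delta^{1/2}\mathcal A^{-1}\Delta(\Phi)$ has defect $\OO(\delta^{a+1/2})$. Asymptotic summation gives $\Phi=\OO(\delta^{1/2})$ with $\Delta(\Phi)=\OO(\lambda^\infty)$.

Now set $Y=\Phi(\lambda,Z)$ and solve the first three equations of \eqref{ode}, with $\lambda$ as the independent variable:
\begin{equation}\label{slow}
\lambda\frac{dZ}{d\lambda}=-\beta^{-1}F_Z(\lambda,Z,\Phi(\lambda,Z)).
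\end{equation}
Start from a small $\lambda^{in}$ with $\beta=\omega$, $\zeta=w=0$, $\mu=g_0$, and let $\lambda$ increase, which means going backwards in time. The following estimates hold as long as $Z$ stays in \eqref{dom}, with constants independent of $\lambda^{in}$.

If $K=1$, then $\zeta=w=0$ throughout. If $K\geq2$, Proposition \ref{p:app}(c) gives
\[\frac d{d\lambda}(\lambda^{\nu-1}w)=O\big(\lambda^{\nu-2}(\lambda+\delta)\big),\qquad\frac d{d\lambda}(\lambda\zeta)=O(|w|).\]
Since $\nu>\frac12$ in this case, $|w|+|\zeta|\lesssim\lambda+\delta$.

Along the curve, $U$ solves \eqref{fnls} up to $O(\lambda^\infty)$ in every Sobolev norm. So $M(U)$ and $E(U)$ differ by $O(\lambda^\infty)$ from their values at $\lambda^{in}$. Evaluating \eqref{mass} and \eqref{action} at $\lambda^{in}$, and using $\lambda^{in}\leq\lambda$ and $2\nu\geq\alpha$, we get
\[|M(U)-KM(Q)|\lesssim\lambda^{2\nu+\kappa},\qquad|E(U)-E_0|\lesssim\lambda^{2\nu+\kappa-\alpha}.\]
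Then \eqref{mass} and \eqref{action} at $\lambda$ give $|\mu-g_0|+|\beta-\omega|\lesssim\lambda^\kappa$.

Hence $Z$ stays in the interior of \eqref{dom} on $[\lambda^{in},\lambda_0]$, with $\lambda_0$ independent of $\lambda^{in}$. Let $\lambda^{in}\to0$ along a sequence for which $Z(\lambda_0)$ converges. We obtain a solution of \eqref{slow} on $(0,\lambda_0]$ with the same bounds. The variables $t$ and $\gamma$ are then recovered by integration.
\end{proof}

\section{Backward uniform estimates}\label{s:back}

From now on $U(t)=U(\Gamma(t))$, with $\Gamma$ given by Lemma \ref{l:traj}, and $t\in[t_0,T)$ with $t_0$ close to $T$. By \eqref{uj}, the bubbles cannot cancel each other, so that
\begin{equation}\label{U}
|U|\approx\sum_j\lambda^{-d/2}Q\Big(\frac{x-z_j}\lambda\Big),\qquad|\nabla^qU|\lesssim\lambda^{-q}|U|,\qquad\lambda^C\lesssim\la x\ra^n|U|\lesssim\lambda^{-C}.
\end{equation}
Let $\ell_0=2d+4$ and $\ell_1=J\ell_0$. It suffices to prove the theorems for integers $\ell\geq d+p\ell_1/(p-1)$. Set
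\[|g|_{r,q}=\sum_{q'\leq q}\|\la x\ra^r\nabla^{q'}g\|_{L^\infty},\qquad\|g\|_\XX=\|g\|_{H^\ell}+|g|_{n,0},\qquad\|g\|_\FF=\|g\|_{H^\ell}+|g|_{n,\ell_1}.\]
Let $\FF_N$ be the Banach space of measurable maps $F:[t_0,T)\to H^\ell$ with finite norm $\operatorname{ess\,sup}_t\lambda(t)^{-N}\|F(t)\|_\FF$. The linearized operator at $U$ is
\[\DD=i\p_t-D^\alpha+f'(U).\]
In this section and the next, $C$ denotes constants independent of $N$. No constant depends on $t_0$.

\begin{proposition}[Uniform estimates for the linearized flow]\label{p:lin}
There is $C$ such that, for $N$ large and $t_0$ close enough to $T$, there are linear operators $\mathcal T$, $\mathcal R$ on $\FF_N$ with $\mathcal TF\in\mathcal C([t_0,T),H^\ell)$ and
\[\DD\mathcal TF=F+\mathcal RF,\qquad\|\mathcal TF(t)\|_\XX\lesssim\lambda^{N-C}\|F\|_{\FF_N},\qquad\|\mathcal RF(t)\|_\FF\lesssim\lambda^{N+1}\|F\|_{\FF_N}.\]
\end{proposition}

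In the proof we assume that $\|F\|_{\FF_N}\leq1$.

\subsection{Decomposition}
For a variation $a(t)$ of $\Gamma(t)$, differentiating the definition of $\Psi$ gives
\begin{equation}\label{tangent}
\DD(dU\,a)=i\,dU\big(\dot a-d(\lambda^{-\alpha}X)a\big)+\mathcal R_0a,\qquad\mathcal R_0a=d\Psi\,a+i\,d^2U(\dot\Gamma-\lambda^{-\alpha}X,a).
\end{equation}
By \eqref{Psi} and Lemma \ref{l:traj}, $\|\mathcal R_0a\|_\FF=O(\lambda^\infty)|a|$.

The map $(\gamma,\log\lambda,b,m,\theta^{(0)},\dots,\theta^{(3)})\mapsto(\gamma_j,\log\lambda_j,b_j,m_j)_j$ given by \eqref{indiv} has a uniformly invertible differential. We may thus use the parameters of the individual bubbles as coordinates. Let $(\mathbf e_l)$ be the family of the $(2d+4)K$ vector fields
\[\p_{\gamma_j},\qquad-\lambda_j\p_{\lambda_j},\qquad\p_{b_j},\qquad\p_{m_j},\qquad-\lambda_j\p_{z_j},\qquad\p_{v_j},\]
and let $(\psi_l)$ be the corresponding family
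\[[iQ]_j,\qquad[\Lambda Q]_j,\qquad[iS]_j,\qquad[\rho]_j,\qquad[\nabla Q]_j,\qquad[iG]_j.\]
In the coordinates $\Gamma$, the components of $\mathbf e_l$ are $O(\delta^{-2})$ along $(\mu,Y_3)$, $O(\delta^{-3/2})$ along $(Y_0,Y_1,Y_2)$, and $O(\delta^{-1})$ along the other variables. By Proposition \ref{p:app}(a), $\mathbf e_lR_k$ and its $y$-derivatives are therefore $O(\delta\varpi)$. Put $e_l=dU\,\mathbf e_l$ and $\|g\|_\lambda^2=\|g\|_{L^2}^2+\lambda^\alpha\|D^{\alpha/2}g\|_{L^2}^2$. By \eqref{weights},
\[\|e_l-\psi_l\|_\lambda\lesssim\lambda^{\alpha/2}.\]
In particular $\|e_l\|_\lambda\lesssim1$, and the matrix $(\la e_{l'},i\psi_l\ra)$ has a bounded inverse.

We look for $\mathcal TF=\eta+dU\,a$, where $\eta$, $a$ and real coefficients $\mathsf c_l(t)$ solve
\begin{gather}
\DD\eta=F-i\sum_l\mathsf c_le_l,\qquad\la\eta,i\psi_l\ra=0\ \mbox{ for all }l,\label{eta}\\
\dot a=d(\lambda^{-\alpha}X)a+\sum_l\mathsf c_l\mathbf e_l.\label{a}
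\end{gather}
By \eqref{tangent}, we then have $\DD\mathcal TF=F+\mathcal RF$ with $\mathcal RF=\mathcal R_0a$.

\subsection{Control of the modulation coefficients}
In this subsection and the next, we multiply $U,\eta,F,e_l,\psi_l$ by $e^{-i\gamma}$ without changing their names. The equation for $\eta$ becomes
\begin{equation}\label{etas}
\p_s\eta=-i\LL\eta-i\lambda^\alpha F-\lambda^\alpha\sum_l\mathsf c_le_l,\qquad\LL=\lambda^\alpha D^\alpha+1-f'(\lambda^{d/2}U).
\end{equation}
We define $\mathsf c$ by requiring that $\p_s\la\eta,i\psi_l\ra=0$, that is,
\[\lambda^\alpha\sum_{l'}\mathsf c_{l'}\la e_{l'},i\psi_l\ra=-\la\eta,\LL\psi_l\ra+\la\eta,i\p_s\psi_l\ra-\lambda^\alpha\la F,\psi_l\ra.\]
On compact time intervals, \eqref{etas} is then a bounded perturbation in $H^\ell$ of the free equation. For $t^{in}<T$, let $\eta$ be its solution on $[t_0,t^{in}]$ with $\eta(t^{in})=0$. It satisfies the orthogonality conditions in \eqref{eta}.

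Since $\theta^{(1)},b_j,v_j=O(\delta)$ and $XW_j=O(\delta Q)$, we have
\begin{equation}\label{ds}
\|\p_s\psi_l\|_{L^2}\lesssim\delta,\qquad|\p_s(\lambda^{d/2}U)|\lesssim\delta\,|\lambda^{d/2}U|.
\end{equation}
Moreover, for $\phi\in\KK$,
\[\|\LL[\phi]_j-[L\phi]_j\|_{L^2}\lesssim\delta+\big\|\,|f'(W_j+T_j)-f'(Q)|\,Q\big\|_{L^2}\lesssim\delta.\]
The last bound is clear if $K=1$. If $K\geq2$, the function in the last norm is $O(\delta Q+\delta^2)$ for $|y|\leq c/\lambda$ and $O(Q)$ elsewhere, so its norm is $O(\delta+\lambda^{n-d/2})=O(\delta)$. Since $L\KK\subset i\KK$, we have $\la\eta,[L\phi]_j\ra=0$. We conclude that
\begin{equation}\label{c}
\lambda^\alpha|\mathsf c|\lesssim\delta\|\eta\|_{L^2}+\|F\|_{L^2}.
\end{equation}

\subsection{Energy functional}

\begin{lemma}[Coercivity and variation of the energy]\label{l:en}
For $t$ close to $T$, if $\la\eta,i\psi_l\ra=0$ for all $l$, then $\la\LL\eta,\eta\ra\gtrsim\|\eta\|_\lambda^2$. Moreover, any $H^{\alpha/2}$ solution of $\p_sh=-i\LL h+g$ satisfies
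\begin{equation}\label{den}
\Big|\frac d{d\tau}\la\LL h,h\ra\Big|\leq C\big(\|h\|_\lambda^2+\delta^{-2}\|g\|_\lambda^2\big).
\end{equation}
\end{lemma}

\begin{proof}
If the first claim fails, there are times tending to $T$ and functions $\eta$ satisfying the orthogonality conditions, with $\|\eta\|_\lambda=1$ and $\limsup\la\LL\eta,\eta\ra\leq0$. Along a subsequence, $\lambda^{d/2}\eta(z_j+\lambda\,\cdot)$ converges weakly in $H^{\alpha/2}$ to some $\eta^j\perp i\KK$. Since the rescaled centers move infinitely far apart, $\sum_j\|\eta^j\|^2_{H^{\alpha/2}}\leq1$. The rescaled potential differs from $\sum_jf'(Q^{(j)})$ by $o(1)$ in $L^\infty$. By local compactness and \eqref{coer},
\[\la\LL\eta,\eta\ra\to1-\sum_j\la f'(Q)\eta^j,\eta^j\ra\geq1-(1-c)\sum_j\|\eta^j\|^2_{H^{\alpha/2}}\geq c,\]
a contradiction.

For the second claim, by density we may take $h$ and $g$ smooth in $x$. Then
\[\p_s\la\LL h,h\ra=\la(\p_s\LL)h,h\ra+2\la\LL h,g\ra,\qquad\p_s\LL=-\alpha b\lambda^\alpha D^\alpha-\p_s\big(f'(\lambda^{d/2}U)\big).\]
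By \eqref{ds} and the homogeneity of $f'$, the last term is $O(\delta)$ in $L^\infty$. Dividing by $\delta$ gives \eqref{den}.
\end{proof}

We apply the lemma to $\eta$. By \eqref{c},
\[\|\eta(\tau)\|_\lambda^2\leq C\int_\tau^{\tau^{in}}\big(\|\eta\|_\lambda^2+\lambda^{2N-2\nu}\big)d\tau'.\]
For $\tau'\geq\tau$ we have
\begin{equation}\label{lam}
e^{-2\omega(\tau'-\tau)}\leq\lambda(\tau')/\lambda(\tau)\leq e^{-\omega(\tau'-\tau)/2}.
\end{equation}
So, for $N$ large, Gronwall's lemma gives $\|\eta\|_\lambda\lesssim\lambda^{N-\nu}$, and then $|\mathsf c|\lesssim\lambda^{N-C}$.

Next let $h=\la D\ra^{\ell-\alpha/2}\eta$, so that $\|h\|_\lambda\gtrsim\lambda^{\alpha/2}\|\eta\|_{H^\ell}$. By \eqref{U} and the symbolic calculus \cite[\S18.1]{Ho}, the commutator of $\la D\ra^{\ell-\alpha/2}$ with $f'(\lambda^{d/2}U)$ maps $H^{\ell-1}$ to $H^{\alpha/2}$ with norm $O(\lambda^{-C})$. Hence $\p_sh=-i\LL h+g$ with
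\[\|g\|_\lambda\leq C\lambda^{-C}\big(\|\eta\|_{H^{\ell-1}}+|\mathsf c|+\lambda^N\big).\]
Also $\|h\|_\lambda^2\leq\la\LL h,h\ra+C\|\eta\|^2_{H^{\ell-\alpha/2}}$. For $\sigma<\ell$ and $\varepsilon>0$, interpolation gives
\[\lambda^{-C}\|\eta\|_{H^\sigma}\leq\varepsilon\|h\|_\lambda+C_\varepsilon\lambda^{-C'}\|\eta\|_{L^2},\]
with $C'$ independent of $N$. Using this with $\sigma=\ell-1$ and $\sigma=\ell-\alpha/2$, we deduce from \eqref{den} that
\[\|h(\tau)\|_\lambda^2\leq C\int_\tau^{\tau^{in}}\|h\|_\lambda^2\,d\tau'+O(\lambda^{2N-C}).\]
For $N$ large, Gronwall's lemma now yields, uniformly in $t^{in}$,
\begin{equation}\label{unif}
\|\eta(t)\|_{H^\ell}+|\mathsf c(t)|\lesssim\lambda^{N-C}.
\end{equation}

Consider two final times $t^{in}<\tilde t^{in}$. On $[t_0,t^{in}]$, the difference of the two solutions solves \eqref{eta} with $F=0$. By Lemma \ref{l:en}, its norm $\|\cdot\|_\lambda$ at time $\tau$ is $O\big(e^{C(\tau^{in}-\tau)}\lambda(t^{in})^{N-\nu}\big)$, which tends to $0$ as $t^{in}\to T$. So $\eta$ converges to a solution of \eqref{eta} on $[t_0,T)$, linear in $F$ and satisfying \eqref{unif}. It is continuous in $H^\ell$ by Duhamel's formula.

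\subsection{End of the proof of Proposition \ref{p:lin}}\mbox{}

\smallskip
\noindent\textbf{Step 1.} \emph{The parameters.} We solve \eqref{a}. Write $a=(a_\gamma,a')$ with $a'=(a_\lambda,a_Z,a_Y)$. The field $X$ does not depend on $\gamma$, and $|Y|\lesssim\delta^{1/2}$ along $\Gamma$. By \eqref{ode}, equation \eqref{a} therefore has the form
\[\p_\tau a_\gamma=O(\delta^{-1})a'+g_\gamma,\qquad\p_\tau a'=\delta^{-1/2}(0,0,\mathcal Aa_Y)+O(1)a'+g',\]
where the $O$ terms are matrices independent of $N$, and $|g_\gamma|+|g'|\lesssim\lambda^{N'}$ with $N'=N-C$. Replace $a_Y$ by the equivalent unknowns
\[\mathsf a_r=\sum_{q=0}^3i^{-rq}A^{-q/4}a_{Y_q},\qquad r=0,1,2,3.\]
Since $A$ is uniformly positive and $\p_\tau A=O(1)$,
\[\p_\tau\mathsf a_r=i^r\delta^{-1/2}A^{1/4}\mathsf a_r+O(1)a'+O(\lambda^{N'}).\]

As $A$ is symmetric, the propagator of the leading term is unitary for $r=1,3$ and is a contraction backwards in time for $r=0$. We integrate these three equations, and those of $a_\lambda,a_Z$, from $\tau=+\infty$. For $r=2$, the propagator decays forwards in time at a rate at least $c\,\delta(t_0)^{-1/2}$, which exceeds $4\omega N'$ if $t_0$ is close to $T$. We integrate this equation from $t_0$ with zero data.

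By \eqref{lam}, each of these integral operators has norm at most $C/N'$ for the norm $\sup\lambda^{-N'}|\cdot|$. For $N$ large, a Neumann series gives a solution $a'=O(\lambda^{N'})$, linear in $F$. It is real because the integration preserves $\mathsf a_3=\overline{\mathsf a_1}$ and the reality of the other unknowns. Integrating the equation of $a_\gamma$ from $+\infty$, we obtain $|a|\lesssim\lambda^{N-C}$.

This proves the bound on $\mathcal RF=\mathcal R_0a$. With \eqref{unif}, it also shows that $\e=\mathcal TF$ satisfies $\|\e\|_{H^\ell}\lesssim\lambda^{N-C}$.

\medskip
\noindent\textbf{Step 2.} \emph{Decay in space.} The kernel of the multiplier $e^{-it|\xi|^\alpha}\la\xi\ra^{-\ell_0}$ is $O(\la t\ra^{d+3}\la x\ra^{-n})$. At low frequency, this follows by subtracting $\la\xi\ra^{-\ell_0}$ and decomposing dyadically as in Lemma \ref{l:Y}, with $d+2$ derivatives. At high frequency, the derivatives of order at most $d+2$ are integrable. Since $\la x\ra^{-n}*\la x\ra^{-r}\lesssim\la x\ra^{-r}$ for $0\leq r\leq n$, we get
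\[|e^{-itD^\alpha}g|_{r,q}\lesssim\la t\ra^{d+3}|g|_{r,q+\ell_0},\qquad0\leq r\leq n.\]
As $\e(t)\to0$ in $H^\ell$ when $t\to T$,
\[\e(t)=i\int_t^Te^{-i(t-t')D^\alpha}\big(F+\mathcal RF-f'(U)\e\big)(t')\,dt'.\]
Here $dt'=\lambda^{\alpha-\nu}d\tau'$ and $\la t'-t\ra\lesssim\lambda(t')^{-\nu}$. By \eqref{U}, $|f'(U)|_{(p-1)n,\ell_1}\lesssim\lambda^{-C}$. Hence, for $0\leq r\leq n$ and $\ell_0\leq q\leq\ell_1$, a bound $|\e|_{r,q}\lesssim\lambda^{N-C}$ implies
\[|\e|_{\min(n,\,r+(p-1)n),\,q-\ell_0}\lesssim\lambda^{N-C'}.\]
The Sobolev embedding gives the bound for $(r,q)=(0,\ell_1)$. After $J$ steps we reach $(r,q)=(n,0)$. This completes the proof. \qed

\section{Construction of the solution}\label{s:con}

Let $\Psi_*=i\p_tU-D^\alpha U+f(U)$. By \eqref{Psi} and Lemma \ref{l:traj}, $\|\Psi_*\|_\FF=O(\lambda^\infty)$. The function $u=U+\e$ solves \eqref{fnls} if and only if
\[\DD\e=-\Psi_*-\NL(\e),\qquad\NL(\e)=f(U+\e)-f(U)-f'(U)\e.\]

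\begin{lemma}\label{l:nl}
If $|\e|,|\e'|\leq\frac12|U|$ pointwise, then
\[\|\NL(\e)-\NL(\e')\|_\FF\lesssim\lambda^{-C}\big(\|\e\|_\XX+\|\e'\|_\XX\big)\|\e-\e'\|_\XX.\]
\end{lemma}

\begin{proof}
We have $\NL(\e)=f(U)\,\mathsf n(h)$, where $h=\e/U$ and $\mathsf n(z)=f(1+z)-1-f'(1)z$. The function $\mathsf n$ is smooth for $|z|<1$ and vanishes to second order at $0$. Let $h'=\e'/U$ and $g=\NL(\e)-\NL(\e')$. By \eqref{U}, $\|h\|_{L^\infty}\lesssim\lambda^{-C}\|\e\|_\XX$, and similarly for $h'$ and $h-h'$. So $|g|_{pn,0}$ satisfies the required bound.

On a unit cube $\mathsf C$ with center $x_{\mathsf C}$, the Moser inequalities give
\begin{multline*}
\|\mathsf n(h)-\mathsf n(h')\|_{H^\ell(\mathsf C)}\lesssim\big(\|h\|_{L^\infty}+\|h'\|_{L^\infty}\big)\|h-h'\|_{H^\ell(\mathsf C)}\\
+\big(\|h\|_{H^\ell(\mathsf C)}+\|h'\|_{H^\ell(\mathsf C)}\big)\|h-h'\|_{L^\infty}.
\end{multline*}
By \eqref{U}, multiplication by $1/U$ has norm $O(\lambda^{-C}\la x_{\mathsf C}\ra^n)$ on $H^\ell(\mathsf C)$, and multiplication by $f(U)$ has norm $O(\lambda^{-C}\la x_{\mathsf C}\ra^{-pn})$. Since $p>1$, squaring and summing over the cubes gives the required bound for $\|g\|_{H^\ell}$.

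Finally, for $q\leq\ell_1$, interpolation gives
\[\|\nabla^qg\|_{L^\infty(\mathsf C)}\lesssim\|g\|_{L^\infty(\mathsf C)}^{1-\vartheta}\|g\|_{W^{\ell-d,\infty}(\mathsf C)}^\vartheta,\qquad\vartheta=\frac q{\ell-d}\leq1-\frac1p.\]
Hence $|g|_{n,\ell_1}\lesssim|g|_{pn,0}+\|g\|_{H^\ell}$.
\end{proof}

\begin{proof}[Proof of the Main Theorem and of Theorem \ref{th:min}]
Fix $N$ large, and consider on the unit ball of $\FF_N$ the map
\[F\mapsto-\Psi_*-\mathcal RF-\NL(\mathcal TF).\]
By Proposition \ref{p:lin} and \eqref{U}, $|\mathcal TF|\lesssim\lambda^{N-C}|U|$. So Lemma \ref{l:nl} applies when $t_0$ is close to $T$. The map has Lipschitz constant $O(\lambda(t_0)+\lambda(t_0)^{N-C})$, and the image of $0$ has norm $O(\lambda(t_0))$. For $t_0$ close to $T$, it is a contraction of the unit ball. Let $F$ be its fixed point. Then
\[u=U+\mathcal TF\in\mathcal C([t_0,T),H^\ell)\]
solves \eqref{fnls}, and $\|u-U\|_{H^\ell}\lesssim\lambda^{N-C}$.

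Since $N$ is large, $M(u)-M(U)\to0$ and $E(u)-E(U)\to0$. By the conservation laws and Lemma \ref{l:traj}, $M(u)=KM(Q)$ and $E(u)=E_0$. Along $\Gamma$, we have $W_j\to Q$ in $H^\ell$, $\lambda_j/\lambda\to1$, $\theta_j\to0$ and $(z_j-x_j)/\lambda\to0$. This proves \eqref{main}.

It remains to integrate
\[\dot\lambda=-\big(\omega+O(\lambda^\kappa)\big)\lambda^{1+\nu-\alpha}.\]
If $\nu\neq\alpha$, then $\frac d{dt}\lambda^{\alpha-\nu}\to(\nu-\alpha)\omega$. For $K\geq2$ we have $\nu-\alpha=(d-\alpha)/2$, which gives (i) and (iii). For $K=1$ we have $\nu-\alpha=-\alpha/2$, which gives Theorem \ref{th:min}.

If $K\geq2$ and $\alpha=d=1$, then $\frac d{dt}\log\lambda=-\omega+O(\lambda^\kappa)$. Thus $T=+\infty$, the error is integrable in time, and $\log\lambda+\omega t$ has a finite limit. A translation in time makes this limit zero, which gives (ii).
\end{proof}

\end{document}
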